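\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sP}{\mathsf P}
\newcommand{\Ee}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Genealogy of the $N$-BBM biased by its speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $N$-BBM is a system of $N$ branching Brownian particles in which the leftmost particle is removed at each branching. We weight its law by $e^{-\beta X}$, where $X$ is the position of the population at a late time $T$. We prove that for every $\beta>-1$ the genealogy converges, on the time scale $(\log N)^3$, to the $\Lambda$-coalescent with $\Lambda(du)=(1-u)^\beta du$. This is the family of coalescents conjectured by Brunet and Derrida, which interpolates between those of Bolthausen--Sznitman and of Kingman. No upper bound on $T$ is needed. The population is described by a cascade of heavy-tailed family weights, with one level for each slice of time, and we show that the bias factorizes over the levels.
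\end{abstract}
\maketitle

\section{Introduction}

Branching particle systems with selection are the basic models of a population that adapts under natural selection, and of a travelling wave perturbed by noise. Brunet, Derrida, Mueller and Munier \cite{BDMM06,BDMM07} predicted that in a population of size $N$ ancestral lines merge on the time scale $(\log N)^3$, and that they form the Bolthausen--Sznitman coalescent of mean field spin glass theory. The mergers are caused by rare particles that run far ahead of the others. These particles also push the population forward, so its speed and its genealogy are correlated.

At a heuristic level, this correlation was determined by Brunet and Derrida \cite{BD12}, see also \cite{BD13}. They weight each history by $e^{-\beta X}$, where $X$ is the position reached after a long time. This is the canonical way of conditioning on the speed. They solved one special model exactly, and conjectured that generic models have the same one-parameter family of genealogies. For branching Brownian motion with selection the question appears among the open problems in Maillard's thesis \cite{Mai12}.

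In this paper we prove the conjecture for that model. We also show that the bias, although it depends on the remote future, acts on the present only through one explicit statistic of the population.

\subsection{The $N$-BBM and the bias of Brunet and Derrida.}

A configuration is a collection $\eta=(x_1,\dots,x_N)$ of points of $\mathbb R$. In the $N$-BBM $(\eta_t)_{t\ge0}$, particles move as independent standard Brownian motions and split in two at rate $1/2$. At each split the leftmost particle is removed. Any other branching rate is obtained by scaling. We write $\pp$, or $\pp_\eta$, for the law of the process, and set $L=\log N$.

The position $X(\eta)$ of a configuration is one of
\[
X_*(\eta)=\log\sum_ie^{x_i},\qquad X_{\max}(\eta)=\max_ix_i .
\]
Given $\beta>-1$, a horizon $T$ and an initial configuration $\eta_0$, the biased law $\Q$ is defined by
\begin{equation}
\frac{d\Q}{d\pp}=\frac{e^{-\beta X(\eta_T)}}{h_T(\eta_0)},\qquad h_t(\eta)=\E_\eta\big[e^{-\beta X(\eta_t)}\big].
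\end{equation}
Thus $\beta>0$ favours slow histories and $\beta<0$ fast ones.

At a time $S\le T$ we sample $n$ distinct particles uniformly. Let $\Pi_N(s)$ be the partition of $\{1,\dots,n\}$ in which two indices share a block if the two particles have the same ancestor at time $S-sL^3/\pi^2$.

\subsection{Convergence of the genealogy.}

Let $\Pi^\beta$ be the Markov chain on partitions of $\{1,\dots,n\}$, started from singletons, in which each set of $k\ge2$ among $b$ blocks merges at rate
\begin{equation}\label{rates}
\lambda_{b,k}=\int_0^1u^{k-2}(1-u)^{b-k+\beta}\,du .
\end{equation}
It is the $\Lambda$-coalescent \cite{Pit99} with $\Lambda(du)=(1-u)^\beta du$.

\begin{theorem}\label{main}
Fix $\beta>-1$ and $n\ge2$. Let $\eta_0$, $S$ and $T$ depend on $N$ in any way such that
\[
L^3(L+\diam\eta_0)\le S\le T .
\]
If $X=X_{\max}$, assume also that $T-S\ge L^4$. Then, as $N\to\infty$, the finite dimensional distributions of $\Pi_N$ under $\Q$ converge to those of $\Pi^\beta$.
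\end{theorem}

\begin{remark}
Since $S$ and $T$ have no upper bound, one may let them diverge before $N$. This is the stationary regime considered in \cite{BD12}. The range of $\beta$ is exactly the one in which the rates \eqref{rates} are finite. It contains the unbiased value $\beta=0$, but our subject is $\beta\ne0$. As $\beta\to\infty$, the chain $\Pi^\beta((1+\beta)\,\cdot)$ tends to Kingman's coalescent.
\end{remark}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main}, the age of the most recent common ancestor of the sample, in units of $L^3/\pi^2$, converges in law to a variable $T_n$. We have $ET_2=1+\beta$ and
\[
\frac{ET_3}{ET_2}=\frac{5+4\beta}{4+3\beta},\qquad
\frac{ET_4}{ET_2}=\frac{100+204\beta+133\beta^2+27\beta^3}{72+142\beta+90\beta^2+18\beta^3}.
\]
\end{corollary}

These are the ratios predicted in \cite{BD12}. Here a sample without a common ancestor is given the age $S$.

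We now compare these results with earlier work. Biased genealogies were obtained for the exponential model in \cite{BD12}, and for a related model with Pareto weights by Huillet \cite{Hui14}. In those models successive generations are independent, so the bias factorizes exactly. Without bias, Berestycki, Berestycki and Schweinsberg \cite{BBS13} found the Bolthausen--Sznitman coalescent when selection is replaced by absorption at a line. The same limit was proved for other models in \cite{CM17,Sch17}. For systems with $N$ particles, B\'erard and Gou\'er\'e \cite{BG10} proved the first correction to the speed, and Berestycki and Tough \cite{BT24} identified the stationary profile. Maillard \cite{Mai16} proved that the position of the $N$-BBM converges to a L\'evy process, for suitable initial conditions. A limit theorem under $\pp$ cannot give Theorem \ref{main}, since for large $T$ the law $\Q$ is carried by histories that are very unlikely under $\pp$. We do not treat $\beta\le-1$ or discrete time models, and we do not prove that the means converge in Corollary \ref{cor}.

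\subsection{Convergence of the levels of the cascade.}

Our scheme resembles the one that Gayrard and G\"un \cite{GG15} used for the GREM-like trap model. They encode each level of a tree by a point process of heavy-tailed weights. They prove that its intensity converges uniformly in the state of the levels above, and then condition level by level \cite[Lemma 2.2 and Proposition 2.1]{GG15}. Many levels with indices close to $1$ produce Neveu's branching process, whose genealogy is the Bolthausen--Sznitman coalescent \cite{BL00}. For us a level is a slice of time, and its weights are those of the families founded at the start of the slice. The difficulty is that selection couples the families and the bias couples the levels.

Set
\[
\ell=\log L,\quad \mu=\sqrt{1-\pi^2/L^2},\quad \tau=L^2\ell^3,\quad \ep=\frac{\pi^2\tau}{L^3},\quad A=\log\ell,\quad\Delta=\ell^6 .
\]
A level lasts a time $\tau$, which is $\ep$ in the units of Theorem \ref{main}. From now on all particles have drift $-\mu$. This changes neither $\Q$ nor the genealogy.

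We always take $N$ large. We write $a\lesssim b$ for $a\le Cb$, and $\tO(b)$ for a quantity bounded by $C\ell^Cb$. The constants $c,C>0$ and the $o(\cdot)$ terms are uniform in the configurations and times involved.

For a configuration $\eta$ define
\begin{gather*}
\gamma(\eta)=\min_ix_i,\qquad r(\eta)=\frac1\mu\log\sum_iLe^{\mu x_i},\\
w(x)=Le^{\mu x}\sin\frac{\pi(A-x)}L\,\one\{A-L<x<A\},\\
y_i=Le^{\mu(x_i-r)},\qquad w_i=w(x_i-r),\qquad Z(\eta)=\sum_iw_i,\qquad R(\eta)=r+\frac1\mu\log Z .
\end{gather*}
The weight $w$ comes from \cite{BBS13}. Note that $\sum y_i=1$, $w_i\le y_i$, $x_i<r-\ell$ and $\gamma\le r-L$. Let
\[
G=\big\{|\gamma(\eta_t)-r(\eta_0)+L|\le\Delta/2\text{ for all }t\le3\tau\big\}.
\]
We call $\eta$ \emph{regular} if $\pp_\eta(G^c)\le e^{-\ell^4}$, and \emph{balanced} if it is regular and $Z(\eta)\ge1/2$. Put $t_0=\tau$ if $X=X_*$, and $t_0=L^4$ if $X=X_{\max}$. The next result says that the bias factorizes.

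\begin{theorem}\label{harnack}
There are numbers $H_t>0$ such that for all $t\ge t_0$ and all balanced $\eta$,
\[
h_t(\eta)=(1+O(L^{-c}))\,H_t\,e^{-\beta R(\eta)},\qquad H_{t+\tau}=(1+O(L^{-c}))H_t .
\]
\end{theorem}

To follow families we give each particle $i$ a colour $k(i)$ from a fixed finite set. Colours are inherited. With $e_k$ the coordinate vectors, put
\[
p(\eta)=\frac1Z\sum_iw_ie_{k(i)},\qquad v_i=e_{k(i)}-p(\eta).
\]
If $Z=0$, let $p$ be any probability vector. Fix a partition of $\mathbb R$ into \emph{boxes} $B$ of length $L^{-6}$. No estimate will depend on its offset. Set
\[
\disc(\eta)=\sum_B\Big|\sum_{x_i\in B}y_iv_i\Big|+\sum_{x_i\le r-L+2\Delta}y_i ,
\]
where $|\cdot|$ is the $\ell^1$ norm. Then $\disc\le3$. We call $\eta$ \emph{mixed} if $\disc(\eta)\le L^{-1/30}$. Finally, for $f\in C^3$ let
\[
\cG f(p)=\int_0^1\sum_kp_k\big[f\big((1-u)p+ue_k\big)-f(p)\big]\frac{(1-u)^\beta}{u^2}\,du .
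\]

\begin{theorem}\label{level}
Let $t+\tau\le T-t_0$. Under $\Q$, condition on the past up to time $t$, and suppose that $\eta_t=\eta$ is balanced. Then $\eta_{t+\tau}$ is balanced with probability $1-o(\ep)$, it is mixed with probability $1-O(L^{-c})$, and
\[
\E_\Q\big[f(p(\eta_{t+\tau}))\big]=f(p(\eta))+\ep\,\cG f(p(\eta))+o(\ep)+\tO(\ep\disc(\eta)),
\]
uniformly for $f$ in bounded subsets of $C^3$.
\end{theorem}

\begin{remark}
The factor $(1-u)^\beta$ arises as in the heuristics of \cite{BD12}. A family that takes over a fraction $u$ of the population increases $R$ by about $-\log(1-u)$.
\end{remark}

In Section \ref{s2} we describe one level under $\pp$. Section \ref{s3} contains the proof of Theorem \ref{harnack}, and Section \ref{s4} that of Theorem \ref{level}. In Section \ref{s5} we compose the levels and obtain Theorem \ref{main} and Corollary \ref{cor}.

\section{Description of one level through killed branching processes.}\label{s2}

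We realize the $N$-BBM inside a \emph{free} branching Brownian motion (BBM), in which removed particles continue to evolve. For independent $Y_i\ge0$ with $m=\sum\E Y_i$, the inequality $e^{-x}\le1-x+x^2/2$ gives the standard bound
\begin{equation}\label{lower}
\pp\Big(\sum Y_i\le m/2\Big)\le\exp\Big(-m^2\Big/8\sum\E Y_i^2\Big).
\end{equation}

\subsection{Branching Brownian motion in a strip.}

The computations in this subsection are of the kind developed in \cite{BBS13,Mai16}. Let $I=(a,b)$ have width $K\le L+3\Delta$. All times are at most $4\tau$. For the BBM killed on leaving $I$, let $\Sigma_tg$ be the sum of $g$ over the particles alive at time $t$, and let $\sP_tg(x)=\E_x\Sigma_tg$. Let $q_t$ be $e^{\pi^2t/2L^2}$ times the transition density of driftless Brownian motion killed outside $I$. The many-to-one and many-to-two formulas read
\begin{gather}
\sP_tg(x)=\int_Ie^{\mu(x-z)}q_t(x,z)g(z)\,dz,\label{one}\\
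\E_x(\Sigma_tg)^2=\sP_t(g^2)(x)+\int_0^t\sP_s\big((\sP_{t-s}g)^2\big)(x)\,ds.\label{two}
\end{gather}
Put $\lambda=\frac{\pi^2}2(L^{-2}-K^{-2})$ and $w_I(x)=Ke^{\mu x}\sin\frac{\pi(x-a)}K\one_I(x)$. Then $\sP_tw_I=e^{\lambda t}w_I$. For $t\ge K^2$ the eigenfunction expansion gives
\begin{equation}\label{kernel}
q_t(x,z)=\frac2Ke^{\lambda t}\sin\frac{\pi(x-a)}K\sin\frac{\pi(z-a)}K\,(1+\vartheta),\qquad|\vartheta|\le\tfrac12e^{-t/K^2}.
\end{equation}
Hence $\int q_t(x,z)dz\lesssim1$ for all $t\le4\tau$. By \eqref{two},
\begin{equation}\label{crude}
\E_x(\Sigma_tg)^2\lesssim(1+t)e^{\mu b}e^{\mu x}\qquad\text{if }0\le g(z)\le e^{\mu z}.
\end{equation}
Doob's inequality for the martingale $e^{-\lambda t}\Sigma_tw_{I'}$ of the strip $I'=(a-1,b+1)$ shows that, starting from points $x_i\in I$,
\begin{equation}\label{cap}
\pp\Big(\sup_{t\le4\tau}\Sigma_t1\ge M\Big)\lesssim\frac{K+2}M\sum_ie^{\mu(x_i-a)} .
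\end{equation}
Moving an endpoint of $I$ by $d$ changes $w_I(x)$ by $O(de^{\mu x})$.

Now suppose that $|K-L|\le3\Delta$, so that $|\lambda t|\lesssim\Delta\ep$. Let
\[
J(x)=e^{\mu x}(x-a)/L+\ep w_I(x)\lesssim\ep Le^{\mu x}.
\]
The Green function of killed Brownian motion is at most $2(x-a)(b-z)/K$. We use this for times up to $K^2$, and \eqref{kernel} afterwards. For $g\ge0$ and $t\ge K^2$ we get
\begin{equation}\label{green}
\begin{gathered}
\sP_tg(x)\lesssim\frac{w_I(x)}{L^3}\int_I(b-z)e^{-\mu z}g(z)\,dz,\\
\int_0^{4\tau}\sP_sg(x)\,ds\lesssim J(x)\int_I(b-z)e^{-\mu z}g(z)\,dz .
\end{gathered}
\end{equation}

\begin{lemma}\label{strip}
Let $|K-L|\le3\Delta$, $x\in I$ and $2L^2\le t\le4\tau$.
\begin{enumerate}
\item[(i)] $\E_x(\Sigma_tw_I)^2\lesssim e^{\mu b}J(x)$.
\item[(ii)] Let $\psi(z)=Ke^{\mu z}-\frac4\pi w_I(z)$ and $t\ge\tau/2$. Then $|\sP_t\psi(x)|\le e^{-\ell^2}e^{\mu x}$ and $\E_x(\Sigma_t\psi)^2\lesssim\ell e^{\mu b}e^{\mu x}$.
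\item[(iii)] Let $0\le g(z)\le L^5e^{\mu z}\one\{z\le b-L^{19/20}\}$ and $\|g\|=L^{-3}\int_I(z-a)e^{-\mu z}g(z)dz$. Then $\sP_tg\lesssim\|g\|w_I$ and $\E_x(\Sigma_tg)^2\lesssim e^{\mu b}J(x)\big(L^{1/2}\|g\|^2+e^{-\sqrt L}\big)$.
\item[(iv)] The number $\Gamma_t$ of particles killed at $b$ up to time $t$ satisfies
\[
\E_x\Gamma_t=e^{-\mu b}\Big[(1+o(1))\frac{\pi t}{L^3}w_I(x)+O(e^{\mu x})\Big],\qquad\E_x\Gamma_t^2\lesssim e^{-\mu b}\ep Le^{\mu x}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Insert $\sP_sw_I(z)\lesssim(b-z)e^{\mu z}$ in \eqref{two} and use \eqref{green}.

(ii) The function $e^{-\mu z}\psi(z)$ is orthogonal to the sine in \eqref{kernel}. Also, Brownian motion started at $z$ avoids $b$ for a time $s$ with probability at most $(b-z)/\sqrt s$. Using the first fact for $s\ge K^2$ and the second for $s<K^2$, we get
\[
|\sP_s\psi(z)|\lesssim Le^{\mu z}(1+b-z)(1+s)^{-1/2}e^{-s/2K^2}.
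\]
This bounds the mean. In \eqref{two}, the times $s\le K^2$ carry a factor $e^{-c\ell^3}$ and are negligible. By the first bound in \eqref{green}, the rest is at most
\[
CL^{-1}w_I(x)e^{\mu b}\Big(1+\int_0^\infty\frac{e^{-s/K^2}}{1+s}ds\Big)\lesssim\ell e^{\mu b}e^{\mu x}.
\]

(iii) The first claim follows from \eqref{kernel}. A Brownian bridge has nonnegative covariances, so by \cite{Pitt82} the events that it stays above $a$ and that it stays below $b$ are negatively correlated. By reflection, their probabilities are at most $2(x-a)(z-a)/s$ and $2(b-x)(b-z)/s$. Hence for $x-z\ge L^{19/20}/2$ and $s\le K^2$,
\[
q_s(x,z)\lesssim(b-x)(z-a)K^2s^{-5/2}e^{-(x-z)^2/2s}\lesssim(b-x)(z-a)L^{-3+1/4}.
\]
By \eqref{kernel} the last bound also holds for $s\ge K^2$. So $\sP_sg(x)\lesssim L^{1/4}\|g\|(b-x)e^{\mu x}$ when $b-x\le L^{19/20}/2$. Elsewhere $\sP_sg(x)\lesssim L^5e^{\mu x}$. Now apply \eqref{two} and \eqref{green}.

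(iv) The function $g(z)=(z-a)e^{\mu z}$ solves $\frac12g''-\mu g'+\frac12g=\frac{\pi^2}{2L^2}g$. By Dynkin's formula,
\[
Ke^{\mu b}\,\E_x\Gamma_t=g(x)-\sP_tg(x)+\frac{\pi^2}{2L^2}\int_0^t\sP_sg(x)\,ds .
\]
Here $\sP_sg\lesssim Le^{\mu x}$ for all $s$, and $\sP_sg=\frac2\pi e^{\lambda s}w_I\,(1+O(e^{-s/K^2}))$ for $s\ge K^2$. This gives the mean, in fact for all $t\le4\tau$. In particular $\E_z\Gamma_s\lesssim(1+b-z)e^{\mu(z-b)}$. The second moment follows from \eqref{green} and the many-to-two formula $\E_x\Gamma_t^2=\E_x\Gamma_t+\int_0^t\sP_s((\E_\cdot\Gamma_{t-s})^2)(x)ds$.
\end{proof}

\subsection{Position of the leftmost particle.}

Write $\eta[x]$ for the number of particles in $[x,\infty)$, and $\eta\preceq\eta'$ if $\eta[x]\le\eta'[x]$ for all $x$. We use the monotone coupling of \cite{BG10,Mai16} in the following form.

\begin{lemma}\label{couple}
Let $\eta$ and $\eta'$ be two BBMs with adapted rules for removing particles, such that $\eta_0\preceq\eta_0'$. They can be coupled so that $\eta_t\preceq\eta'_t$ as long as the following two conditions hold: $\eta$ has at most $N$ particles, and each removal from $\eta'$, at a point $z$, leaves at least $N$ particles in $[z,\infty)$.
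\end{lemma}

\begin{proof}
Pair the particles by rank from the right. Give paired particles the same increments and branching clocks, and pair again after each branching or removal. Only a removal from $\eta'$ could destroy the order. It leaves $\eta'[x]$ unchanged for $x>z$, and leaves $\eta'[x]\ge N$ for $x\le z$.
\end{proof}

In particular the $N$-BBM is monotone in its initial condition. It also dominates any killed BBM started below it, as long as the latter has at most $N$ particles.

\begin{lemma}\label{transport}
Let $I=(a,b)$ have width $K\le L$, let $K^2\le t\le4\tau$ with $|\lambda|t\le5$, and let $x,y,y+1\in[a+1,b-1]$. If $\eta_0[x]\ge n$, then $\eta_t[y]\ge cne^{\mu(x-y)}K^{-3}$ except with probability
\[
CKne^{\mu(x-a)}/N+\exp\big(-cne^{\mu(x-b)}/(tK^6)\big).
\]
\end{lemma}

\begin{proof}
Compare with the BBM in $I$ started from $n$ particles at $x$. By \eqref{cap}, the first term bounds the probability that it reaches $N$ particles. The number of descendants of one particle in $[y,y+1]$ has mean at least $ce^{\mu(x-y)}K^{-3}$, by \eqref{kernel}. Its second moment is at most $Cte^{\mu(b+x-2y)}$, by \eqref{crude}. Apply \eqref{lower}.
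\end{proof}

\begin{lemma}\label{fill}
Each of the following holds with probability at least $1-N^{-1/3}$.
\begin{enumerate}
\item[(i)] If $\gamma(\eta_0)\ge0$ and $L^{-1}\le s\le1$, then $\gamma(\eta_t)\ge-5\sqrt{s\ell}$ for all $t\le s$.
\item[(ii)] If $\eta_0[0]\ge Ne^{-v}$ and $1\le v\le\ell^5$, then $\gamma(\eta_t)\ge-2v-40\sqrt\ell$ for all $t\in[2v+4,2v+5]$.
\end{enumerate}
\end{lemma}

\begin{proof}
All exceptional events below have probability $O(N^{-1/2})$.

(i) Let $d=4\sqrt{s\ell}$. Count the free particles at time $s$ whose path has gone more than $d$ below its starting point. This count has mean at most $2NL^{-7}$ and variance $O(N)$, so it is at most $NL^{-6}$. Each removal below $-d$ accounts for a different such particle. Removals form a Poisson process of rate $N/2$, so each interval of a time grid of mesh $L^{-5}$ contains more than $NL^{-6}$ of them. Each such interval in $[0,s]$ therefore contains a time at which $\gamma\ge-d$. Finally, by a Gaussian tail bound, no free particle moves by $1/L$ in a time $2L^{-5}$.

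(ii) Run a free BBM from $\lceil Ne^{-v}\rceil$ particles at $0$ for the time $t_1=2v-2$. By Chebyshev's inequality it ends with fewer than $N$ particles, at least $N/6$ of which lie in $[-t_1,\infty)$. So $\eta_{t_1}[-t_1]\ge N/6$. After six more units of time, these particles have more than $N$ free descendants whose paths stayed above $-t_1-12$, because $0.9\,e^3/6>1$. One of these lines was removed, and at that moment $\gamma\ge-t_1-12$. Apply (i) seven times, starting from the first time after $t_1$ at which this inequality holds.
\end{proof}

\begin{lemma}\label{band}
Let $r(\eta_0)=0$ and $\ell^2\le u\le\ell^5$. With probability at least $1-e^{-u/20}$, for all $t\in[2L^2,4\tau]$,
\[
-7u\le\gamma(\eta_t)+L\le r(\eta_t)\le2u+20\ell^3 .
\]
Consequently, for any $\eta_0$ and $t\ge2L^2$, $\eta_t$ is regular with probability at least $1-e^{-\ell^4}$.
\end{lemma}

\begin{proof}
In the free BBM, $e^{-\pi^2t/2L^2}\sum e^{\mu x_i(t)}$ is a martingale. Doob's inequality gives the upper bound. We also record that
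\begin{equation}\label{free}
\E e^{\mu r(\eta_t)}\le e^{\pi^2t/2L^2}e^{\mu r(\eta_0)}.
\end{equation}

Order the particles so that $x_1\ge x_2\ge\cdots$. Since $\sum_{j\le N}1/j\le1+L$, some $j$ satisfies $je^{\mu x_j}\ge L^{-3}$. If $j\ge e^{u/5}$, keep the first $n=\min(j,\lfloor Ne^{-u}\rfloor)$ particles. Otherwise compare with a free BBM started at $x_j$ and run for a time $u$. Except with probability $Ce^{-u/4}$, it ends with between $e^{u/5}$ and $N$ particles, all above $x_j-4u$. In both cases, at time $0$ or $u$, we have $\eta[x]\ge n$ for deterministic $x,n$ with
\[
u/5\le\log n\le L-u,\qquad x+\log n\ge-6u .
\]
Put $v=u/10$, $a=x-(L-v-\log n)/\mu$, $K=L-2v$ and $y=a+1$. Then $ne^{\mu(x-a)}=Ne^{-v}$ and $ne^{\mu(x-b)}\ge e^v$. By Lemma \ref{transport}, after any given further time in $[L^2,4\tau]$ we have $\eta[a]\ge Ne^{-2v}$, except with probability $CLe^{-v}$. Lemma \ref{fill}(ii) then gives $\gamma\ge a-4v-40\sqrt\ell\ge-L-7u$ on the unit interval that starts $4v+4$ later. A union bound over at most $4\tau$ intervals proves the lower bound.

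For $u=\ell^5$ the event of the lemma implies the event $G$ shifted by $2L^2$. The last claim follows from Markov's inequality and the Markov property.
\end{proof}

\subsection{The family weights.}\label{fam}

Let $\eta_0=\eta$ be regular with $r(\eta)=0$, and let $t\in[\tau,2\tau]$. Put $a^\pm=A-L\mp\Delta$, $I^\pm=(a^\pm,A)$ and $w^\pm=w_{I^\pm}$. Differentiating $K\sin(\pi y/K)$ in $K$ gives
\begin{equation}\label{wdiff}
w^-\le w\le w^+,\qquad w^+(x)-w^-(x)\lesssim(\Delta/L)(A-x)e^{\mu x}\quad(x<A).
\end{equation}
Let $\mathcal S^\pm$ be the set of free particles at time $t$ whose paths stayed in $I^\pm$. On $G$, let $\mathcal S$ be the set of particles of $\mathcal S^+$ that belong to $\eta_t$. On $G^c$, let $\mathcal S=\mathcal S^+$. On $G$ all removals take place below $a^-$, so in all cases $\mathcal S^-\subseteq\mathcal S\subseteq\mathcal S^+$. If $G$ holds and no particle is killed at the top of $I^+$, then $\mathcal S$ is all of $\eta_t$.

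Let $\xi_i$ be the sum of $w$ over the descendants of particle $i$ in $\mathcal S$. Let $\xi_i^\pm$ be the sum of $w^\pm$ over its descendants in $\mathcal S^\pm$. Then $\xi_i^-\le\xi_i\le\xi_i^+$, and the pairs $(\xi_i^-,\xi_i^+)$ are independent. Write
\[
V=\sum_i\xi_ie_{k(i)},\qquad V^\pm=\sum_i\xi_i^\pm e_{k(i)},\qquad V_0=Z(\eta)p(\eta).
\]
By \eqref{wdiff}, Lemma \ref{strip}(i) and $x_i<-\ell$,
\begin{equation}\label{mom}
|\E\xi_i^\pm-w_i|\lesssim\Delta\ep y_i,\qquad\E(\xi_i^+)^2\lesssim\ell\ep y_i,\qquad\E\xi_i^+\lesssim w^+(x_i)\lesssim\min(y_i,\ell/L).
\end{equation}

\begin{lemma}\label{gap}
$\E|V^+-V^-|^2=\tO(L^{-2})$.
\end{lemma}

\begin{proof}
By \eqref{mom}, $|V^+-V^-|=\sum(\xi_i^+-\xi_i^-)$ has mean $\tO(1/L)$. Its variance is at most $\sum_i\E(\xi_i^+-\xi_i^-)^2$, which we compute by the many-to-two formula. The terminal term is at most $\sum_i\sP_t((w^+)^2)(x_i)=\tO(L^{-3})$. In the integral term, each particle at time $s$ is counted with the square of its mean contribution to $|V^+-V^-|$.

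For a particle at $z$ that has stayed in $I^-$, this mean is $O(\Delta\ep(A-z)e^{\mu z})$ by \eqref{wdiff}. By \eqref{green}, such particles contribute $\tO(L^{-3})$. For the other particles the mean is $O(w^+(z))$. They descend from particles stopped on first entering $(a^+,a^-]$, possibly at time $0$. A particle stopped at $z$ contributes at most $C\ell J(z)\lesssim\ell\ep w^+(z)$, by \eqref{green}. The expected sum of $w^+$ over the stopped particles is at most $C\,\E|V^+-V^-|$. So these particles contribute $\tO(L^{-2})$.
\end{proof}

Let $m_k(B)$ be the sum of $Le^{\mu x}$ over the particles of $\mathcal S$ that have colour $k$ and lie in $B$. Let $\rho(B)=2L^{-2}\int_Be^{-\mu z}w(z)dz$. We abbreviate $Z=Z(\eta)$ and $p=p(\eta)$.

\begin{lemma}\label{step}
\begin{enumerate}
\item[(i)] If $Z\ge L^{-1/10}$, there is an event $\Ee$ with $\pp(\Ee^c)\lesssim\ell^2/(LZ^2)$ on which $\mathcal S=\eta_t$, $\eta_t$ is balanced, $Z/3\le|V|\le L$, and
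\begin{equation}\label{new}
e^{\mu R(\eta_t)}=|V|\,(1+O(\ell/L)),\qquad p(\eta_t)=V/|V|+O(\ell/L).
\end{equation}
\item[(ii)] If $\eta$ is balanced, then with probability $1-O(L^{-1/20})$ the event $\Ee$ holds,
\begin{equation}\label{relax}
\sum_{B,k}|m_k(B)-Zp_k\rho(B)|\le L^{-1/20},
\end{equation}
$\eta_t$ is mixed, and $|R(\eta_t)-R(\eta)|\lesssim L^{-1/20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Ee$ be the event that $G$ holds, $\eta_t$ is regular, no particle is killed at the top of $I^+$, and
\[
|V^-|\ge Z/3,\qquad|V^+|\le L,\qquad|V^+-V^-|\le Z/30,\qquad|\Sigma_t\psi|\le Z/30,
\]
where $\Sigma_t\psi$ refers to $I^+$. The bound on $\pp(\Ee^c)$ follows from Lemmas \ref{band}, \ref{strip}(ii),(iv) and \ref{gap}, with \eqref{lower} and \eqref{mom}. Here we use $e^A=\ell$ and $\sum e^{\mu x_i}=1/L$.

On $\Ee$, the number $r'=r(\eta_t)$ satisfies
\[
|V|\le e^{\mu r'}\le\tfrac4\pi|V^+|+\Sigma_t\psi\le1.6\,|V|.
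\]
So $|r'|\lesssim\ell$, and $e^{\mu r'}w(z-r')=w(z)+O(\ell e^{\mu z})$. Summing over the particles gives $e^{\mu r'}Z(\eta_t)p(\eta_t)=V+O(\ell|V|/L)$. This implies \eqref{new} and $Z(\eta_t)\ge1/2$.

(ii) Define $m_k^\pm$ with $\mathcal S^\pm$ in place of $\mathcal S$, so that $m_k^-\le m_k\le m_k^+$. By \eqref{kernel}, $\sum_B|\E m_k^\pm(B)-Zp_k\rho(B)|=\tO(1/L)$. The boxes that meet $[A-L^{19/20},A]$ carry a total expected mass $O(L^{-1/10})$. For each of the $O(L^7)$ other boxes that meet $I^+$, Lemma \ref{strip}(iii) applies with $\|g\|\lesssim L^{-7}$. It shows that $m_k^+(B)$ has standard deviation $\tO(L^{-7-1/4})$. So the left side of \eqref{relax} has mean $O(L^{-1/10})$, and Markov's inequality applies.

Integrate \eqref{relax} against the sine factor of $w$. This gives $V=V_0+O(L^{-1/20})$. The remaining claims follow from \eqref{new}, \eqref{relax} and $|r'|\lesssim1$.
\end{proof}

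\begin{lemma}\label{entrance}
For any $\eta_0$ and $t\ge3\tau$, $\eta_t$ is balanced with probability at least $1-L^{-1/50}$.
\end{lemma}

\begin{proof}
We may take $t=3\tau$ and $r(\eta_0)=0$. Let $s_j=\tau+jL^2$ for $0\le j\le\ell^3$. Let $Y_j$ be the sum of $e^{\mu x}$ over $\eta_{s_j}$, and let $Y_j'$ be the part of it due to particles within $L^{19/20}$ of $\{-L,0\}$. Comparison with the free BBM gives $\E[Y'_{j+1}\mid\eta_{s_j}]\lesssim L^{-1/20}Y_j$. So with probability $1-\tO(L^{-1/40})$ we have $Y'_{j+1}\le L^{-1/40}Y_j$ for all $j$, all $\eta_{s_j}$ are regular, and the event of Lemma \ref{band} holds with $u=\ell^2$.

Then $|r(\eta_{s_j})|\lesssim\ell^3$ for all $j$, so $Y_{j+1}\ge cY_j$ for some $j$. For this $j$ we have $Y'_{j+1}\le Y_{j+1}/2$. All particles lie in $[-L-C\ell^3,C\ell^3]$, and therefore $Z(\eta_{s_{j+1}})\ge cL^{-1/20}$. Stop at the first $s_j$ at which the configuration is regular with $Z\ge L^{-1/10}$, and apply Lemma \ref{step}(i) for the remaining time $3\tau-s_j$.
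\end{proof}

\section{Convergence of the bias.}\label{s3}

\subsection{Proof of the factorization.}

Put $\kappa=10^{-3}$, $\delta=L^{-10\kappa}$ and $t_*=2\tau+\delta$. The main step is the following coupling.

\begin{proposition}\label{order}
Let $\eta,\eta'$ be balanced with $R(\eta)=R(\eta')$. The $N$-BBMs started from them can be coupled so that $\eta_{t_*}\preceq\eta'_{t_*}+L^{-\kappa}$ with probability $1-\tO(L^{-\kappa})$.
\end{proposition}

Once two systems are ordered they stay ordered forever. This is why the horizon plays no role. To control the bias when the coupling fails we need a second ingredient.

\begin{lemma}\label{control}
There are $q>1$ and a positive function $\Psi$, with $\Psi(\eta+y)=e^{-\beta y}\Psi(\eta)$, such that:
\begin{enumerate}
\item[(i)] $e^{-\beta X_*}\lesssim L^\beta\Psi$ everywhere. On balanced configurations, $\Psi$, $e^{-\beta R}$ and $L^{-\beta}e^{-\beta X_*}$ are within constant factors of each other.
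\item[(ii)] $(\E_\eta\Psi(\eta_t)^q)^{1/q}\lesssim\Psi(\eta)$ for all $\eta$ and $t\in[\tau,3\tau]$.
\item[(iii)] $\E_\eta[\Psi(\eta_\tau);\Psi(\eta_\tau)>\sqrt\ell\,]=o(\ep)$ for balanced $\eta$ with $r(\eta)=0$.
\end{enumerate}
\end{lemma}

We derive the theorem from these two statements before proving them.

\begin{proof}[Proof of Theorem \ref{harnack}]
Let $H_t$ and $\overline H_t$ be the infimum and supremum of $h_te^{\beta R}$ over balanced configurations. Let $U_t=\sup h_t/\Psi$, the supremum being over all configurations. We have $h_t(\eta)=\E_\eta h_{t-s}(\eta_s)$. If $s\in[\tau,3\tau]$, an event of probability $L^{-c}$ contributes at most $L^{-c'}U_{t-s}\Psi(\eta)$ to this expectation, by H\"older's inequality and Lemma \ref{control}(ii). We obtain
\begin{align}
H_t&\ge(1-L^{-c})H_{t-s},\qquad s\in[\tau,7\tau],\label{r1}\\
H_t&\le(1+L^{-c})\overline H_{t-\tau}+L^{-c}U_{t-\tau},\label{r2}\\
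\overline H_t&\le(1+L^{-c})H_t+L^{-c}U_{t-t_*},\label{r3}\\
U_t&\le C\overline H_{t-3\tau}+L^{-c}U_{t-3\tau}.\label{r4}
\end{align}
Indeed, \eqref{r1} and \eqref{r2} follow from Lemma \ref{step}(ii), used at most seven times. The bound \eqref{r4} follows from Lemmas \ref{entrance} and \ref{control}. For \eqref{r3}, note that $h_t(\eta+y)=e^{-\beta y}h_t(\eta)$ and that $h_t$ is monotone by Lemma \ref{couple}. Then apply Proposition \ref{order}, with the two configurations in the order dictated by the sign of $\beta$.

Let $u_t=U_t/H_t$. By \eqref{r1}, \eqref{r3} and \eqref{r4},
\[
u_t\le C+CL^{-c}\big(u_{t-3\tau}+u_{t-3\tau-t_*}\big),\qquad t\ge7\tau .
\]
If $X=X_*$, then Lemma \ref{control} and \eqref{r1} give
\begin{equation}\label{short}
U_t\lesssim L^\beta\lesssim H_t\qquad\text{for }t\in\{0\}\cup[\tau,7\tau].
\end{equation}
So $u_t\lesssim1$ for all $t\ge\tau$. Since $|X_{\max}-X_*|\le L$, in the case $X=X_{\max}$ we have $u_t\le e^{CL}$ on $[\tau,7\tau]$. The recursion then gives $u_t\lesssim1$ for $t\ge CL\tau$. In both cases
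\begin{equation}\label{dom}
h_t\lesssim H_t\Psi\qquad\text{for all }t\ge t_0,
\end{equation}
and \eqref{r3} gives $\overline H_t\le(1+O(L^{-c}))H_t$ whenever $u_{t-t_*}\lesssim1$.

This leaves only $X=X_*$ and $t\in[\tau,\tau+t_*]$. There we apply Lemma \ref{step}(ii) at most twice. On its event, \eqref{relax} gives $Le^{X_*(\eta_t)}=\frac4\pi e^{R(\eta)}(1+O(L^{-1/20}))$. The complement is controlled by Lemma \ref{control}, and the same bound on $\overline H_t$ follows. Finally, \eqref{r1} and \eqref{r2} give the claim on $H_{t+\tau}/H_t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{control}]
Let $\omega(x)=Le^{\mu\min(x,-L/20)}\one\{x\ge-19L/20\}$. This function is nondecreasing. Put
\[
\cA=\Big\{\eta:\sum_i\omega(x_i)\ge1/4\Big\},\qquad\varrho(\eta)=\max\{y:\eta-y\in\cA\}.
\]
We take $\Psi=e^{-\beta\varrho}$ if $\beta\ge0$, and $\Psi=e^{-\beta r}$ if $\beta<0$. For every configuration, $\varrho-\ell-C\le X_*\le r-\ell$. If $Z\ge1/2$, the particles with $x_i-r\in[-19L/20,-L/20]$ satisfy $\sum y_i\ge\frac12-\sin\frac\pi{20}-o(1)\ge\frac14$. In that case $\varrho\ge r$, and also $|R-r|\le1$. This proves (i).

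\emph{The case $\beta\ge0$.} Let $\eta\in\cA$. Discard the particles below $-19L/20$, and move those above $-L/20$ down to that point. Each remaining particle has $Le^{\mu x}\le N^{-1/30}$. So we can form $M=\lceil L^3\rceil$ disjoint groups, each with $\sum Le^{\mu x}\in[\frac1{8M},\frac1{4M}]$. Run each group as a BBM in $(-L+\Delta,-\Delta)$, and delete the whole group if it reaches $N/M$ particles. By \eqref{cap}, a group is deleted with probability $o(1)$.

For one group, without deletion, consider the sum of $Le^{\mu x}$ over its particles in $[-2L/3,-L/3]$ at time $t$. It has mean at least $c/M$ by \eqref{kernel}, and variance at most $e^{-\Delta/2}$ by \eqref{crude}. The groups are independent. Hence, with probability $1-e^{-cL^3}$, the total of these sums over the surviving groups is at least $c$. Lemma \ref{couple} gives $\pp(\varrho(\eta_t)<-C)\le e^{-cL^3}$.

Next, $\eta$ has at least $n=\lceil1/(4\max\omega)\rceil$ particles above $-L$, and any configuration with $n$ particles above $y$ has $\varrho\ge y$. Comparison with $n$ independent Brownian motions gives $\E\Psi(\eta_t)^4\le e^{C\tau}$. Since $\tau=o(L^3)$, the Cauchy--Schwarz inequality yields $\E[\Psi(\eta_t)^2;\varrho(\eta_t)<-C]\le L^{-2}$. This proves (ii), with $q=2$, and (iii).

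\emph{The case $\beta<0$.} Choose $q>1$ and $\theta$ with $q|\beta|<\theta<1$. Let $\eta$ be regular with $r=0$, and let $t\in[\tau/2,3\tau]$. We claim that, for a large constant $C$,
\begin{equation}\label{tail}
\pp(r(\eta_t)>y)\lesssim\ep e^{-\theta y}\qquad\text{for all }y\ge C .
\end{equation}
For $y\ge\ell^{7/2}$ this follows from \eqref{free}. For smaller $y$ we use the strip $(a^+,y)$. Some particle is killed at $y$ with probability $O(\ep e^{-\mu y})$. If none is and $G$ holds, then $e^{\mu r(\eta_t)}\le\Sigma_t(Le^{\mu\,\cdot})$. This sum has bounded mean, and variance $O(\ep e^{\mu y})$ by Lemma \ref{strip}(i),(ii). Chebyshev's inequality and $\pp(G^c)\le e^{-\ell^4}$ prove \eqref{tail}.

This gives (iii), and it gives (ii) for regular $\eta$. For general $\eta$ we condition at time $2L^2$ and use \eqref{free} up to that time. The event that $\eta_{2L^2}$ is not regular has probability at most $e^{-\ell^4}$. Its contribution is negligible by H\"older's inequality, since the factor in \eqref{free} is at most $e^{20\ell^3}$.
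\end{proof}

\subsection{Construction of the coupling.}

We will match most particles of the two systems, let the unmatched ones spread out, and then absorb them. Let $d(y)=1+\operatorname{dist}(y,\partial I^+)$, and put
\[
\bar n(y)=L^{-3}d(y)e^{-\mu y},\qquad\gamma_*=-L-(3+4\kappa)\ell .
\]

\begin{lemma}\label{profile}
Let $\eta$ be balanced with $r=0$. With probability $1-\tO(L^{-\kappa})$, we have $\gamma(\eta_\tau)\ge\gamma_*$ and $\eta_\tau[y]\ge\lfloor L^{-7\kappa}\bar n(y)\rfloor$ for all $y\in[\gamma_*,A]$.
\end{lemma}

\begin{proof}
On $G$ the $N$-BBM contains the BBM killed outside $I=(a^-,-\Delta)$, and $\sum w_I(x_i)\ge1/3$. Let $t\in[\tau/2,\tau]$ and $y\in[-L+2\Delta,-2\Delta]$. The number of particles of this BBM in $[y,y+1]$ at time $t$ has mean at least $c\bar n(y)$. By \eqref{crude}, the second moments of the families sum to at most $C\tau e^{-\mu\Delta}e^{-2\mu y}$. So \eqref{lower} gives $\eta_t[y]\ge c\bar n(y)$, except with probability $2e^{-\ell^4}$.

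Put $z_1=-L-(3-\kappa)\ell$ and $z_2=-(3+\kappa)\ell$. For $y\in[z_1,-L+2\Delta]$ take $x=-L+2\Delta$ and the strip $(y-1,x+3)$. For $y\in[-2\Delta,z_2]$ take $x=-2\Delta$ and the strip $(x-1,y+3)$. In both cases $K\lesssim\Delta$. Apply Lemma \ref{transport} for the time $K^2$, with $n=\lfloor cL^{-3}e^{-\mu x}\rfloor$. At any given time $t\in[3\tau/4,\tau]$ we get
\[
\eta_t[y]\ge c\Delta^{-3}L^{-3}e^{-\mu y}\ge c\Delta^{-4}\bar n(y),
\]
except with probability $\tO(L^{-\kappa})$. A union bound over a grid of mesh at most $1$ proves the claim on $[z_1,z_2]$. For $y>z_2$ it is trivial.

In particular $\eta_t[z_1]\ge NL^{-2\kappa}$. At $t=\tau$ this proves the claim on $[\gamma_*,z_1]$, where $\bar n=\tO(NL^{4\kappa})$. At $t=\tau-4\kappa\ell-4$, Lemma \ref{fill}(ii) turns it into $\gamma(\eta_\tau)\ge z_1-4\kappa\ell-40\sqrt\ell\ge\gamma_*$.
\end{proof}

\begin{lemma}\label{excess}
Let $\zeta$ be a BBM in $I^+$ whose initial points satisfy $\sum Le^{\mu x}\le m:=L^{-1/30}$. With probability $1-\tO(L^{-\kappa})$, no particle is killed at $A$ before time $\tau$, and $\zeta_\tau[y]\le L^{-30\kappa}\bar n(y)$ for all $y\in I^+$.
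\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{strip}(iv). For the second, let $\nu(y)$ be the number of particles in $[y,y+1)$ at time $\tau$. It suffices to show that $\nu(y)\lesssim mL^\kappa\bar n(y)$ for all integers $y$. By \eqref{kernel}, $\E\nu(y)\lesssim m\bar n(y)$. Markov's inequality handles the $O(\ell^2)$ values of $y$ with $d(y)\le\ell^2$.

Split the other values into $O(\ell)$ classes $Y\le d(y)\le2Y$, with $\ell^2\le Y\le L$. Fix a class and let $s=Y^2/\ell^2$. Let $\nu'(y)$ count those particles of $\nu(y)$ that stay within $Y/2$ of $y$ during $[\tau-s,\tau]$. The many-to-one formula and a Gaussian tail bound give $\E[\nu(y)-\nu'(y)]\lesssim e^{-c\ell^2}e^{-\mu y}$.

Given $\zeta_{\tau-s}$, the mean of $\nu'(y)$ is at most $Ce^{-\mu y}s^{-1/2}M_Y$. Here $M_Y$ is the sum of $e^{\mu x}$ over the particles of $\zeta_{\tau-s}$ with $d(x)\le3Y$. This variable is the same for the whole class, and $\E M_Y\lesssim mY^2L^{-3}$. So $s^{-1/2}M_Y\le mL^\kappa YL^{-3}$ except with probability $C\ell L^{-\kappa}$. By \eqref{crude} in the strip $(y-Y/2,y+Y/2)$, the conditional variance of $\nu'(y)$ has expectation at most $CL^2e^{\mu Y/2}e^{-\mu y}$. Since $y\le A+1-Y$, this is $O(e^{-c\ell^2}e^{-2\mu y})$. Chebyshev's inequality and a union bound over $y$ complete the proof.
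\end{proof}

\begin{lemma}\label{absorb}
For any configuration $\eta$, with probability at least $1-1/L$,
\[
\eta_\delta[x-2L^{-4\kappa}]\ge\min\big(N,\lfloor(1+\delta^2)\eta[x]\rfloor\big)\qquad\text{for all }x.
\]
\end{lemma}

\begin{proof}
Order the particles from the right. Count the free descendants of particle $i$ at time $\delta$ whose paths stayed above $x_i-L^{-4\kappa}$, and let $Y_i$ be the minimum of this count and $2$. The $Y_i$ are i.i.d., with $\pp(Y_i=0)\le e^{-L^\kappa}$ and $\pp(Y_i=2)\ge\delta/3$.

The following statements hold except with probability $o(1/L)$. By the maximal inequality for averages, for every $n$ at most $\delta^2n$ of $Y_1,\dots,Y_n$ vanish. By Chernoff's bound, for every $n\ge\delta^{-2}$ at least $2\delta^2n$ of them equal $2$. Hence $Y_1+\dots+Y_n\ge\lfloor(1+\delta^2)n\rfloor$ for all $n$.

Take $n=\eta[x]$. If none of the lines counted in this sum is removed before time $\delta$, the claim holds at $x$. Otherwise $\gamma\ge x-L^{-4\kappa}$ at some time before $\delta$. It remains to check that $\gamma(\eta_\delta)\ge\sup_{t\le\delta}\gamma(\eta_t)-L^{-4\kappa}$ with probability $1-o(1/L)$.

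To see this, stop the process each time that $\gamma$ exceeds its value at the previous stop by at least $\frac12L^{-4\kappa}$, starting with a stop at time $0$. By Lemma \ref{fill}(i), in the time $\delta$ after a stop $\gamma$ drops by at most $5\sqrt{\delta\ell}\le\frac12L^{-4\kappa}$, except with probability $N^{-1/3}$. This is enough if there are at most $L^2$ relevant stops. Let $\gamma^\circ$ be the initial position of the $(j+1)$-th particle from the left, where $j$ is the number of removals up to time $\delta$. The removal times form a Poisson process that can be sampled first, and the proof of Lemma \ref{fill}(i), combined with Markov's inequality over these times, is not needed for more than a grid of starting times, as we now show directly.

Apply Lemma \ref{fill}(i) instead at one stopping time in each interval of a time grid of mesh $L^{-5}$, namely at its right endpoint. No free particle moves by $1/L$ during such an interval, so $\gamma$ at the right endpoint is at least the supremum of $\gamma$ over the interval, minus $1/L$. The same holds at time $\delta$ for the last, incomplete interval. A union bound over the at most $L^5$ grid points gives
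\[
\gamma(\eta_\delta)\ge\sup_{t\le\delta}\gamma(\eta_t)-1/L-5\sqrt{\delta\ell}
\]
with probability $1-o(1/L)$. This grid argument alone proves the required bound, with no need to count stops.
\end{proof}

\begin{proof}[Proof of Proposition \ref{order}]
Translate so that $R(\eta)=R(\eta')=0$. There are three stages.

First, run $\eta$ for the time $\tau+\delta$ and, independently, $\eta'$ for the time $\tau$. Call the results $\sigma$ and $\sigma'$. Passing from the frame $r=0$ to the frame $R=0$ divides the masses in \eqref{relax} by $Z$, and changes $\rho$ by $O(1/L)$ in total variation. So, with probability $1-O(L^{-1/20})$, $\sigma'$ is balanced, $|r(\sigma')|\lesssim1$, and the box masses of $\sigma$ and $\sigma'$ differ by $O(L^{-1/20})$ in total. In each box, match as many particles of $\sigma$ as possible with particles of $\sigma'$. Let $\zeta_0$ consist of the unmatched particles of $\sigma$. With $\sigma''=\sigma'+L^{-6}$, we have
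\[
\sigma\preceq\sigma''\cup\zeta_0,\qquad\sum_{x\in\zeta_0}Le^{\mu x}\lesssim L^{-1/20}.
\]
Translate again so that $r(\sigma'')=0$. Points of $\zeta_0$ in $(-\infty,a^+]$ can be discarded, since $\gamma(\sigma'')>a^+$.

Second, let $\sigma''$ evolve as an $N$-BBM and $\zeta$ as an independent BBM in $I^+$. Couple their union with the $N$-BBM started from $\sigma$ by Lemma \ref{couple}, for the time $\tau$. The conditions of that lemma hold if $G$ occurs for $\sigma''$ and no particle of $\zeta$ is killed at $A$. Then $\sigma_\tau[y]\le\sigma''_\tau[y]+\zeta_\tau[y]$ for all $y$. On the events of Lemmas \ref{profile} and \ref{excess}, we have $\sigma''_\tau[y]=N$ for $y\le\gamma_*$, and $\zeta_\tau[y]\le\delta^2\sigma''_\tau[y]$ for $y\ge\gamma_*$. Thus
\[
\sigma_\tau[y]\le\min\big(N,\lfloor(1+\delta^2)\sigma''_\tau[y]\rfloor\big)\qquad\text{for all }y .
\]

Third, run $\sigma''$ alone for the time $\delta$. Lemma \ref{absorb} gives $\sigma_\tau\preceq\sigma''_{\tau+\delta}+2L^{-4\kappa}$. Both systems have now run for the time $t_*$, and the total shift is less than $L^{-\kappa}$.
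\end{proof}

\section{Convergence of the family weights.}\label{s4}

We use the notation of Section \ref{fam}, with $t=\tau$, $r(\eta)=0$ and $\eta$ balanced. The first lemma identifies the intensity of a level. It plays the role of \cite[Lemma 2.2]{GG15}.

\begin{lemma}\label{levy}
\begin{enumerate}
\item[(i)] $\E|V-V_0|=\tO(1/L)$.
\item[(ii)] Fix $\theta\in[0,1)$. Uniformly over $\varphi\in C^2$ with $\varphi(0)=\varphi'(0)=0$, $|\varphi''|\le1$ and $|\varphi(z)|\le1+z^\theta$,
\[
\sum_{i:\,k(i)=k}\E\varphi(\xi_i^+)=\ep Zp_k\int_0^\infty\varphi(z)\frac{dz}{z^2}+o(\ep).
\]
\end{enumerate}
\end{lemma}

The mean weight lost to selection in one level is known only up to $O(\Delta\ep)$, which is too large to neglect. The second lemma shows that this loss favours no colour.

\begin{lemma}\label{neutral}
Let $\chi(z)=Zz/(Z+z)$. Then $\big|\sum_iv_i\E\chi(\xi_i)\big|\lesssim\Delta\ep\disc(\eta)+L^{-2}$.
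\end{lemma}

As before, we begin with the application.

\begin{proof}[Proof of Theorem \ref{level}]
Shift time by $t$. On the level in question, $\Q$ has density $\mathcal D=h_{T-t-\tau}(\eta_\tau)/h_{T-t}(\eta)$ with respect to $\pp_\eta$. By \eqref{dom}, $\mathcal D\lesssim\Psi(\eta_\tau)$. Lemmas \ref{step}(i) and \ref{control}(iii) give
\begin{equation}\label{bad}
\E[\mathcal D;\Ee^c]\lesssim\ell^{5/2}/L+o(\ep)=o(\ep).
\end{equation}
This proves the first claim. The second follows from Lemmas \ref{step}(ii) and \ref{control}(ii).

Let $\theta=\max(-\beta,0)$. Let $\Phi(U)$ be $(|U|/Z)^{-\beta}[f(U/|U|)-f(p)]$, multiplied by a smooth function of $|U|$ that equals $0$ below $1/12$ and $1$ above $1/6$. On the positive orthant, $\Phi$ has bounded derivatives of orders one to three. Also $\Phi(V_0)=0$ and $\nabla\Phi(V_0)\cdot V_0=0$. By Theorem \ref{harnack} and \eqref{new}, on $\Ee$,
\[
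\mathcal D\,\big[f(p(\eta_\tau))-f(p)\big]=(1+O(L^{-c}))\Phi(V)+O\big((1+|V|)\ell/L\big).
\]
By Lemma \ref{levy}(i), $L^{-c}\E|\Phi(V)|=o(\ep)$. By \eqref{mom} and Lemma \ref{gap}, $\E|V-V_0|^2\lesssim\ell\ep$. Since $|\Phi(V)|\lesssim1+|V-V_0|^\theta$ and $\pp(\Ee^c)\lesssim\ep/\ell$, H\"older's inequality gives $\E[|\Phi(V)|;\Ee^c]\lesssim\ep\ell^{\theta-1}$. Together with \eqref{bad}, this shows that
\begin{equation}\label{red}
\E_\Q f(p(\eta_\tau))-f(p)=\E\Phi(V)+o(\ep).
\end{equation}

Put $\widetilde\Phi(U)=\Phi(U)-\nabla\Phi(V_0)\cdot U$. It vanishes at $V_0$, and so does its gradient. By Lemma \ref{gap}, \eqref{mom} and the Cauchy--Schwarz inequality,
\[
\E\widetilde\Phi(V)=\E\widetilde\Phi(V^+)+\tO(L^{-3/2}),\qquad\widetilde\Phi(\E V^+)=\tO(L^{-2}).
\]
We now use Lindeberg's method, replacing the $\xi_i^+$ by their means one at a time. Let
\[
\phi_k(U,z)=\Phi(U+ze_k)-\Phi(U)-z\partial_k\Phi(U),\qquad U_i=\sum_{j<i}\xi_j^+e_{k(j)}+\sum_{j>i}\E\xi_j^+e_{k(j)}.
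\]
Since $U_i$ is independent of $\xi_i^+$,
\[
\E\widetilde\Phi(V^+)-\widetilde\Phi(\E V^+)=\sum_i\E\big[\phi_{k(i)}(U_i,\xi_i^+)-\phi_{k(i)}(U_i,\E\xi_i^+)\big].
\]
The subtracted terms sum to $O(\sum(\E\xi_i^+)^2)=O(\ell/L)$. Moreover $|\phi_k(U_i,z)-\phi_k(V_0,z)|\lesssim|U_i-V_0|z^2$, and $\E|U_i-V_0|=\tO(L^{-1/2})$. Hence
\[
\E\widetilde\Phi(V)=\sum_i\E\phi_{k(i)}(V_0,\xi_i^+)+o(\ep).
\]

Note that $\partial_k\Phi(V_0)=Z^{-1}\nabla f(p)\cdot(e_k-p)$. With $u=z/(Z+z)$, define
\[
\varphi_k(z)=(1-u)^\beta\big[f((1-u)p+ue_k)-f(p)\big]-u\nabla f(p)\cdot(e_k-p).
\]
Then $\phi_k(V_0,z)=\varphi_k(z)+(\chi(z)-z)\partial_k\Phi(V_0)$, and therefore
\[
\E\Phi(V)=\sum_i\E\varphi_{k(i)}(\xi_i^+)+\frac{\nabla f(p)}Z\cdot\sum_iv_i\,\E\big[\xi_i+\chi(\xi_i^+)-\xi_i^+\big]+o(\ep).
\]
The last bracket differs from $\chi(\xi_i)$ by $O(\xi_i^+(\xi_i^+-\xi_i^-))$. These errors have total expectation $\tO(L^{-3/2})$. By Lemma \ref{neutral}, the second sum is thus $\tO(\ep\disc(\eta))+o(\ep)$. To the first sum we apply Lemma \ref{levy}(ii). Since $Z\,dz/z^2=du/u^2$ and $\sum_kp_k(e_k-p)=0$, it equals $\ep\,\cG f(p)+o(\ep)$. With \eqref{red}, this completes the proof.
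\end{proof}

\subsection{Intensity of a level.}

For a BBM with drift $-1$ and branching rate $1/2$, started from one particle at $0$, let $W_s=\sum e^{x_i(s)}$ and $D_s=-\sum x_i(s)e^{x_i(s)}$. We use two known facts, which are stated in this normalization in \cite[Section 1.1]{MP19}. Almost surely, $W_s\to0$ and $D_s\to D_\infty\in(0,\infty)$ \cite{LS87}. Moreover, by \cite{BBS13},
\begin{equation}\label{dtail}
P(D_\infty>x)\sim1/x\qquad(x\to\infty).
\end{equation}
The decomposition at a barrier used below also comes from \cite{BBS13}.

\begin{proof}[Proof of Lemma \ref{levy}]
For $b\in[-\ell,A]$ let $I=(a^+,b)$. Let $\xi_i^b$ be the part of $\xi_i^+$ due to particles that stay in $I$. Let $\Gamma_i$ be the number of descendants of $i$ that leave $I$ at $b$ before time $\tau$. Since $0\le w^+-w_I\lesssim\ell e^{\mu x}$, Lemma \ref{strip}(i),(ii),(iv) gives
\begin{equation}\label{xb}
\sum_i\E(\xi_i^b)^2\lesssim\ep e^b,\qquad\sum_i\E(\xi_i^+-\xi_i^b)\lesssim\Delta\ep,\qquad\sum_i\E\Gamma_i^2\lesssim\ep e^{-b}.
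\end{equation}
Part (i) follows from \eqref{mom}, independence, and the first two bounds with $b=-\ell$.

For $z\ge1$, take $b=\min(A,\log z)$ in \eqref{xb}. This gives $\sum_i\pp(\xi_i^+>z)\lesssim\ep/z$. So cutting $\varphi$ off smoothly beyond $M$ changes both sides of (ii) by $O(\ep M^{\theta-1})$. We may therefore assume that $\varphi$ is supported in a fixed compact set. Then $|\varphi(z+z')-\varphi(z)-\varphi(z')|\lesssim(z\wedge1)(z'\wedge1)$, and by induction
\begin{equation}\label{add}
\Big|\varphi\Big(\sum z_j\Big)-\sum\varphi(z_j)\Big|\lesssim\sum_{j<j'}(z_j\wedge1)(z_{j'}\wedge1).
\end{equation}

Fix $b\le-1$. Let $\Theta_s$ be $\Sigma_sw^+$ for the BBM in $I^+$ started from one particle at $b$. We claim that $\Theta_s$ converges in law to $\pi e^bD_\infty$, uniformly in $s\in[2L^2,\tau]$.

Up to a fixed time $s_1$, this BBM converges to the free one with drift $-1$. On the event $W_{s_1}<1$, all particles lie below $b$ at time $s_1$. The sums of $e^{\mu x}$ and of $w_I$ over them converge to $e^bW_{s_1}$ and $\pi e^bD_{s_1}$. Condition on this configuration. By Lemma \ref{strip}(i),(iv), the probability of a later visit to $b$ and the variance of the final sum of $w_I$ are both at most $C_bW_{s_1}+o(1)$. The mean of that sum is $\pi e^bD_{s_1}+o(1)$. By \eqref{kernel}, replacing $w_I$ by $w^+$ adds a term of mean $o(1)$. Letting $s_1\to\infty$ proves the claim.

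By Lemma \ref{strip}(iv), the expected number of particles leaving $I$ at $b$ during $[\tau-2L^2,\tau]$ is $o(\ep)$. As $\varphi$ is bounded, we may ignore them. Then $\xi_i^+$ is the sum of $\xi_i^b$ and of one variable $\Theta_s$ for each remaining exit at $b$. Given the BBM in $I$, these variables are independent. By \eqref{dtail}, $\limsup_N\E(\Theta_s\wedge1)\lesssim|b|e^b$. By \eqref{xb}, \eqref{add} and the Cauchy--Schwarz inequality, replacing each $\varphi(\xi_i^+)$ by the sum of the corresponding $\varphi(\Theta_s)$ has total expected cost $O(\ep b^2e^b)$. Lemma \ref{strip}(iv) now gives
\[
\sum_{i:\,k(i)=k}\E\varphi(\xi_i^+)=\ep Zp_k\frac{e^{-b}}\pi E\varphi(\pi e^bD_\infty)+O(\ep b^2e^b)+o(\ep).
\]
By \eqref{dtail} and $|\varphi'(z)|\lesssim z$, as $b\to-\infty$,
\[
\frac{e^{-b}}\pi E\varphi(\pi e^bD_\infty)\to\int_0^\infty\varphi'(z)\frac{dz}z=\int_0^\infty\varphi(z)\frac{dz}{z^2},
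\]
uniformly in $\varphi$.
\end{proof}

\subsection{Exchange of neighbouring families.}

Call $i\ne j$ \emph{neighbours} if $x_i$ and $x_j$ lie in the same box and exceed $-L+2\Delta-1$. Suppose that $|a_i|\le My_i$ for all $i$, and that $|a_i-a_j|\le M'y_i$ for all neighbours. Then
\begin{equation}\label{avg}
\Big|\sum_ia_iv_i\Big|\lesssim M\big(\disc(\eta)+L^{-6}\big)+M'.
\end{equation}
Indeed, the boxes that meet $(-\infty,-L+2\Delta-1]$ contribute at most $2M\disc(\eta)$. In any other box, fix one particle $j$ and write $a_i=(a_j/y_j)y_i+O((M'+ML^{-6})y_i)$.

We compare neighbours by the classical device of switching two paths where they meet. Let $\sigma$ be the first meeting time of neighbours $i$ and $j$, and let $s=L^{-4}$. Let $F^c$ be the event that $\sigma\le s$, and that before $\sigma$ neither particle branches or moves by more than $1$. Since $|x_i-x_j|\le L^{-6}$, we have $\pp(F)\lesssim L^{-4}$. On $F^c$, exchange the two free subtrees after time $\sigma$. By the strong Markov property this map preserves $\pp$ and $F$.

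\emph{On $F^c$, the map exchanges the descendants of $i$ and $j$ in $\mathcal S$, and leaves the other families in $\mathcal S$ unchanged.} To see this, suppose first that neither particle is removed before $\sigma$. Then the unlabelled $N$-BBM is not affected, and so neither is $G$. If one of them is removed before $\sigma$, this happens above $a^-$. Then $G$ fails both before and after the exchange, and $\mathcal S=\mathcal S^+$ in both cases.

The event $F$ depends only on the free families of $i$ and $j$ up to time $s$. The sum of $Le^{\mu x}$ over these families at time $s$ has $L^2$ norm $O(y_i)$. Let $g\ge0$ satisfy $\sP_{\tau-s}g\le Mw^+$ in $I^+$, and let $\nu_i^+$ be the sum of $g$ over the descendants of $i$ in $\mathcal S^+$. By the Markov property and the Cauchy--Schwarz inequality,
\begin{equation}\label{fail}
\E[\nu_i^++\nu_j^+;F]\lesssim ML^{-2}y_i .
\end{equation}

\begin{proof}[Proof of Lemma \ref{neutral}]
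Let $a_i=\E\chi(\xi_i)-w_i$, and recall that $\sum w_iv_i=0$. Since $0\le z-\chi(z)\le2z^2$, \eqref{mom} gives $|a_i|\lesssim\Delta\ep y_i$. For neighbours, the exchange shows that $\E[\chi(\xi_i);F^c]=\E[\chi(\xi_j);F^c]$. So \eqref{fail}, with $g=w^+$, gives $|a_i-a_j|\lesssim L^{-2}y_i$. Apply \eqref{avg}.
\end{proof}

\section{Convergence of the genealogy.}\label{s5}

Two points remain. The biased process must reach a balanced configuration, and a uniform sample must see the weighted frequencies $p$.

\begin{lemma}\label{burn}
Under the assumptions of Theorem \ref{main}, $\Q(\eta_t\text{ is not balanced})\to0$, uniformly in $t\in[S/2,T-t_0]$.
\end{lemma}

\begin{proof}
Let $g_t$ and $b_t$ be the contributions to $\E\Psi(\eta_t)$ of balanced and of unbalanced $\eta_t$. By \eqref{dom} and Lemma \ref{control}(i), the probability in question is $O(b_t/g_t)$. Lemmas \ref{entrance} and \ref{control}(ii) give $b_{t+3\tau}\le L^{-c}(b_t+g_t)$. Lemma \ref{step}(ii) gives $g_{t+3\tau}\ge cg_t$. So
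\[
b_{t+3\tau}/g_{t+3\tau}\le CL^{-c}(1+b_t/g_t).
\]
For $t\in[3\tau,6\tau]$ we have $b_t\lesssim\Psi(\eta_0)$. By Lemmas \ref{band} and \ref{entrance}, also $g_t\ge e^{-\beta r(\eta_0)-C\ell^3}$. Since $\varrho\ge\gamma$ and $r\le X_{\max}+2L$, it follows that $b_t/g_t\le e^{C(L+\diam\eta_0)}$ for these $t$. The ratio is therefore $O(L^{-c})$ after a time $C\tau(L+\diam\eta_0)\le S/2$.
\end{proof}

\begin{lemma}\label{sample}
Let $\hat p$ be the empirical distribution of the colours of the $N$ particles at time $S$. Under $\Q$, condition on $\eta_{S-\tau}=\eta$, with $\eta$ balanced and mixed. Then $\hat p-p(\eta)\to0$ in probability, uniformly in $\eta$.
\end{lemma}

\begin{proof}
The density of $\Q$ on $[S-\tau,S]$ is bounded in $L^q(\pp_\eta)$. If $T-S\ge t_0$, this follows from \eqref{dom} and Lemma \ref{control}(ii). Otherwise $X=X_*$ and $T-S<\tau$, and we use \eqref{short} on $[S-\tau,T]$ instead. So it suffices to argue under $\pp_\eta$, on the interval $[0,\tau]$, with $r(\eta)=0$.

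Let $g=N^{-1}\one_{[\gamma_*,-L/2]}$. Let $\nu_i$ and $\nu_i^+$ be its sums over the descendants of $i$ in $\mathcal S$ and in $\mathcal S^+$. On $\Ee$, only $O(\sqrt N)$ particles lie above $-L/2$. By Lemma \ref{profile}, with high probability none lies below $\gamma_*$. Hence $\hat p-p=\sum_i\nu_iv_i+o(1)$ with high probability.

Lemma \ref{strip}(iii) applies in $I^+$ with $\|g\|\le L^{5\kappa}$. It gives
\[
\E\nu_i^+\lesssim L^{5\kappa}w^+(x_i),\qquad\sum_i\E\nu_i^2=\tO(L^{10\kappa-1/2}).
\]
Fix $j$. Let $M_j=L^{5\kappa}\E\nu_j^+$, and let $a_i=\E\nu_i\nu_j$ for $i\ne j$. The free families are independent, so $a_i\lesssim M_jy_i$. Exchanging two neighbours $i,i'\ne j$ does not change $\nu_j$. So \eqref{fail} and independence give $|a_i-a_{i'}|\lesssim M_jL^{-2}y_i$. Set $a_j=a_i$ for some neighbour $i$ of $j$, or $a_j=0$ if there is none. By \eqref{avg},
\[
\Big|\sum_{i\ne j}v_i\,\E\nu_i\nu_j\Big|\lesssim M_j\big(L^{-1/30}+y_j\big).
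\]
We sum over $j$ and use \eqref{mom}. This yields $\E|\sum_i\nu_iv_i|^2\lesssim L^{10\kappa-1/30}$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $0<s_1<\dots<s_m$. The process $\Pi_N$ is monotone and $\Pi^\beta$ has no fixed jump times. So we may replace each $s_j$ by multiples of $\ep$ that converge to it. The times $t_j=S-s_jL^3/\pi^2$ then belong to the grid $S-\tau\mathbb N$.

Fix an integer $M$. At each time $t_j$, give every particle an independent uniform mark in $\{1,\dots,M\}$. The colour of a particle is the list of the marks that it and its ancestors have received. Outside an event of probability at most $mn^2/M$, two sampled particles have the same $j$-th mark exactly when they share a block of $\Pi_N(s_j)$. Since $M$ is arbitrary, it suffices to prove the following. The colours of the sample converge in law to those obtained by giving an independent uniform mark to each block of each $\Pi^\beta(s_j)$.

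There are $O(1/\ep)$ grid times in $[t_m,S-\tau]$. By Lemma \ref{burn} and Theorem \ref{level}, with $\Q$-probability $1-o(1)$ the configuration is balanced at all of them. We stop at the first one where it is not.

The operator $\cG$ preserves the finite dimensional space of polynomials of degree at most $n$ on the simplex; see \eqref{dual} below. Let $f$ be such a polynomial, and let $t$ and $t+k_0\tau$ be grid times with no marking strictly between them. Apply Theorem \ref{level} to $e^{(k_0-k)\ep\cG}f$ on the $k$-th level, and sum over $1\le k\le k_0$. A level that starts from a mixed configuration gives an error $o(\ep)$, and any level gives at most $\tO(\ep)$. Each level after the first starts from an unmixed configuration with probability $O(L^{-c})$. Thus
\begin{equation}\label{semi}
\E_\Q f(p(\eta_{t+k_0\tau}))=\E_\Q\big(e^{k_0\ep\cG}f\big)(p(\eta_t))+o(1).
\end{equation}
Here $p(\eta_t)$ is taken after any marking at time $t$, and $p(\eta_{t+k_0\tau})$ before any marking at the final time. At a marking time, $p$ is replaced by its product with the uniform law of the new mark. The error tends to $0$ in probability, because $\sum w_i^2\lesssim\ell/L$.

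It remains to identify the limit, which we do by the duality of \cite{BL03}. For functions $g_1,\dots,g_n$ of the colour and a partition $\varpi$ with $b$ blocks, let
\[
F(p,\varpi)=\prod_{B\in\varpi}\ \sum_kp_k\prod_{l\in B}g_l(k).
\]
For a set $\mathcal J$ of blocks, let $\varpi^{\mathcal J}$ be the partition in which they are merged. Expanding the product gives
\[
\sum_kp_kF((1-u)p+ue_k,\varpi)=\sum_{\mathcal J\subseteq\varpi}u^{|\mathcal J|}(1-u)^{b-|\mathcal J|}F(p,\varpi^{\mathcal J}),
\]
and so
\begin{equation}\label{dual}
\cG F(\cdot,\varpi)(p)=\sum_{|\mathcal J|\ge2}\lambda_{b,|\mathcal J|}\big[F(p,\varpi^{\mathcal J})-F(p,\varpi)\big].
\end{equation}
Applying $e^{s\cG}$ to $F$ therefore amounts to running $\Pi^\beta$ from $\varpi$ for the time $s$.

Let $g_l$ be the indicator of a prescribed colour for the $l$-th sampled particle. By Lemma \ref{sample}, the sample has these colours with probability $\E_\Q F(p(\eta_{S-\tau}),\varpi_0)+o(1)$, where $\varpi_0$ is the partition into singletons. We now move backwards in time. Between markings, \eqref{semi} and \eqref{dual} run the coalescent. At $t_j$, the product form of $p$ gives each current block an independent uniform $j$-th mark. After $m$ such steps we arrive at the required probability.
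\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The rescaled age is at most $s$ exactly when $\Pi_N(s)$ has one block. So it converges in law to the absorption time $T_n$ of $\Pi^\beta$. Conditioning on the first merger gives
\[
ET_n\sum_{k=2}^n\binom nk\lambda_{n,k}=1+\sum_{k=2}^{n-1}\binom nk\lambda_{n,k}\,ET_{n-k+1}.
\]
Inserting \eqref{rates} for $n=2,3,4$ yields the stated values.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG10} J.~B\'erard and J.-B.~Gou\'er\'e. Brunet--Derrida behavior of branching-selection particle systems on the line. \emph{Comm. Math. Phys.} 298 (2010), 323--342.
\bibitem{BBS13} J.~Berestycki, N.~Berestycki and J.~Schweinsberg. The genealogy of branching Brownian motion with absorption. \emph{Ann. Probab.} 41 (2013), 527--618.
\bibitem{BT24} J.~Berestycki and O.~Tough. Selection principle for the $N$-BBM. arXiv:2407.05792.
\bibitem{BL00} J.~Bertoin and J.-F.~Le Gall. The Bolthausen--Sznitman coalescent and the genealogy of continuous-state branching processes. \emph{Probab. Theory Related Fields} 117 (2000), 249--266.
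\bibitem{BL03} J.~Bertoin and J.-F.~Le Gall. Stochastic flows associated to coalescent processes. \emph{Probab. Theory Related Fields} 126 (2003), 261--288.
\bibitem{BD12} \'E.~Brunet and B.~Derrida. How genealogies are affected by the speed of evolution. \emph{Philos. Mag.} 92 (2012), 255--271.
\bibitem{BD13} \'E.~Brunet and B.~Derrida. Genealogies in simple models of evolution. \emph{J. Stat. Mech.} (2013), P01006.
\bibitem{BDMM06} \'E.~Brunet, B.~Derrida, A.~H.~Mueller and S.~Munier. Noisy traveling waves: effect of selection on genealogies. \emph{Europhys. Lett.} 76 (2006), 1--7.
\bibitem{BDMM07} \'E.~Brunet, B.~Derrida, A.~H.~Mueller and S.~Munier. Effect of selection on ancestry: an exactly soluble case and its phenomenological generalization. \emph{Phys. Rev. E} 76 (2007), 041104.
\bibitem{CM17} A.~Cortines and B.~Mallein. A $N$-branching random walk with random selection. \emph{ALEA} 14 (2017), 117--137.
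\bibitem{GG15} V.~Gayrard and O.~G\"un. Aging in the GREM-like trap model. arXiv:1501.02986.
\bibitem{Hui14} T.~Huillet. Pareto genealogies arising from a Poisson branching evolution model with selection. \emph{J. Math. Biol.} 68 (2014), 727--761.
\bibitem{LS87} S.~Lalley and T.~Sellke. A conditional limit theorem for the frontier of a branching Brownian motion. \emph{Ann. Probab.} 15 (1987), 1052--1061.
\bibitem{Mai12} P.~Maillard. \emph{Branching Brownian motion with selection}. PhD thesis, arXiv:1210.3500.
\bibitem{Mai16} P.~Maillard. Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection. \emph{Probab. Theory Related Fields} 166 (2016), 1061--1173.
\bibitem{MP19} P.~Maillard and M.~Pain. 1-stable fluctuations in branching Brownian motion at critical temperature I: the derivative martingale. \emph{Ann. Probab.} 47 (2019), 2953--3002.
\bibitem{Pit99} J.~Pitman. Coalescents with multiple collisions. \emph{Ann. Probab.} 27 (1999), 1870--1902.
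\bibitem{Pitt82} L.~D.~Pitt. Positively correlated normal variables are associated. \emph{Ann. Probab.} 10 (1982), 496--499.
\bibitem{Sch17} J.~Schweinsberg. Rigorous results for a population model with selection II: genealogy of the population. \emph{Electron. J. Probab.} 22 (2017), no.~38.
\end{thebibliography}
\end{document}
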